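# Semi-Streaming Reachability and Shortest Paths in $O(n^{0.139})$ Passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many passes over the edges of a directed graph are needed to compute distances from a source in $\widetilde O(n)$ space? The best known bound, even for reachability, is $n^{1/3+o(1)}$, due to Hoppenworth, Li, Mahabadi, and Tarnawski [HLMT26]. We give a randomized algorithm that computes exact single-source shortest paths in $O(n^{0.139})$ passes.

The algorithm covers the graph by a hierarchy of overlapping blocks and solves the blocks recursively. Allowing overlap makes the blocks much smaller than in previous constructions. The overlap is paid for only in preprocessing, because a search can assign each vertex to polylogarithmically many blocks.

## 1 Introduction

A *semi-streaming* algorithm reads the edges of an $n$-vertex graph in arbitrary order, possibly several times, and keeps $\widetilde O(n)$ words of memory. Its cost is the number of passes. Directed **single-source reachability** and **single-source shortest paths** (SSSP) are basic problems in this model, and their pass complexity is unknown.

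Breadth-first search advances by one edge per pass, so it may take $n-1$ passes. Adding shortcut edges reduces this to $n^{1/2+o(1)}$ for reachability [JLS19, AJJST22]. Recently, [HLMT26] obtained $n^{1/3+o(1)}$ passes for exact SSSP using *implicit hopsets*. These store small vertex sets, called *blocks*, and recover the distances inside a block from the stream when a search needs them.

Both approaches have limits. Linear-size shortcut sets can require diameter $\Omega(n^{1/4})$ [BH23, VXX24]. The improved implicit shortcut sets asked for in the conclusion of [HLMT26], combined with the search of that paper, would also give only about $n^{1/4}$ passes.

### 1.1 Our results

Let
$$
N^*=\min_{u>0}\frac{2(1+u)(1+u^2)}{u}=7.2214\ldots,\qquad c^*=1/N^*=0.1384\ldots
$$

**Theorem 1 (Streaming shortest paths).** *For every constant $\delta>0$, there is a randomized streaming algorithm with the following guarantee. Given an $n$-vertex directed graph with nonnegative, polynomially bounded integer weights and a source $s$, it computes the exact distances from $s$ and a shortest-path tree with high probability. It uses $\widetilde O(n)$ space and $O(n^{c^*+\delta})$ passes. In particular, $O(n^{0.139})$ passes suffice.*

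The last sentence follows from $N^*>7.2$, which is the inequality $u^3+u^2-2.6u+1>0$ for $u>0$.

Ghosh and Janfaza [GJ26] show that a $p$-pass semi-streaming algorithm for single-source reachability gives $O(p\log n)$-pass algorithms for topological sorting and strongly connected components. This yields the following.

**Corollary 2.** *Single-source reachability, topological sorting, and strongly connected components have randomized semi-streaming algorithms with $O(n^{0.139})$ passes.*

### 1.2 Overlapping blocks

The decompositions of [JLS19, CFR20] shrink subproblems by a factor of about $K^2$ while cutting a path into about $K$ pieces. We add a second parameter $L$. Unless a path can be routed through a stored vertex, we divide it into two portions:

- a prefix, cut into about $K$ pieces, in disjoint blocks that are smaller by a factor of $K^2L$;
- a suffix, cut only polylogarithmically often, in blocks that are smaller by a factor of $K$.

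Blocks of the second kind, which we call *shells*, cover each vertex about $L$ times on average. We preprocess all of them before we know where the search will enter. The search itself uses only polylogarithmically many shells per vertex.

### 1.3 Related work

The best known semi-streaming lower bound is $\Omega(\log n/\log\log n)$ passes [GO16]. In undirected graphs, $(1+\varepsilon)$-approximate distances take only polylogarithmically many passes [AHS25].

We use several known ideas.

- Blocks, and searching them in Dijkstra order with amortized space, come from [HLMT26]. Advancing in distance windows is also the idea of $\Delta$-stepping [MS03].
- Partitioning by distances to sampled vertices, and the counting argument in Lemma 9, come from [Fin18, JLS19, CFR20]. Building a structure one distance scale at a time appears in [CFR20, HJS26].
- Random-shift clustering is due to [MPX13]. Its stability under deletions is used in [FG19].
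- Lemma 11 combines random priorities, as in [Coh97], with the logarithmic method of [BS80].
- The reduction from exact to approximate distances is due to [RHMGZ23].
- Confining the next steps of Dijkstra's algorithm to a small subgraph is used for parallel SSSP in [KNS25]; see also [HLLZ26].

The new ingredients are the shells, their assignment during a search, and the recursion that balances preprocessing against searching. We prove all the lemmas needed for Theorem 1.

**Organization.** Sections 2 and 3 contain an overview and preliminaries. Section 4 proves Theorem 1 from three main lemmas. Section 5 constructs the blocks, and Section 6 searches them. Appendix A reduces exact to approximate SSSP.

## 2 Technical Overview

### 2.1 Solving blocks recursively

Suppose that shortest paths in an $x$-vertex graph split into $K$ pieces, each inside a block. We search in about $K$ rounds and solve the subproblems inside the blocks recursively. This gives us two resources.

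The first is space. We show that the subproblems of all rounds have total size $\widetilde O(x)$. A typical round therefore has $K$ times more memory per vertex than its caller.

The second is time for preprocessing. The blocks do not depend on the source, so they can all be preprocessed simultaneously. Once they are polynomially smaller than $x$, we can afford polynomially many exact SSSP computations in each. We call this allowance *credit*.

### 2.2 Small blocks and shells

Consider reachability in a block with $b$ vertices, and let $\mathrm{Out}(v)$ be the set of vertices reachable from $v$. Sample about $K$ vertices, and group the vertices into *cells* according to which samples they reach. A path changes cells about $K$ times. Within a cell, any two sets $\mathrm{Out}(v)$ differ in about $b/K$ elements at most.

We divide each cell into *diamonds*. A diamond has an entry $e$ that reaches all its vertices and an exit $f$ that they all reach, both in the same cell. After visiting the diamond, a path stays in $\mathrm{Out}(e)$. If it enters $\mathrm{Out}(f)$, we route it through $f$. Otherwise it stays in the *shell* $\mathrm{Out}(e)\setminus\mathrm{Out}(f)$, which has about $b/K$ vertices at most.

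We keep the shells of about $KL$ diamonds, called *gates*, sampled with probability proportional to size. The diamonds that a path visits before its first gate then have total size about $b/(KL)$. Another $K$ cuts place this prefix in blocks of size about $b/(K^2L)$.

### 2.3 Choosing one shell per vertex

Call a gate *triggered* once the search reaches it. Consider vertices that no triggered exit reaches. Such a vertex lies in the shell of a triggered gate exactly when the gate's entry reaches it. Along a path of such vertices, the set of these shells can only grow. If each vertex picks its first shell in a random order, the choice changes only $O(\log n)$ times along the path. Section 6 extends this argument to weights and to gates that are triggered adaptively.

### 2.4 The exponent

We aim for $x^{1/N}$ passes and measure gains in units of shrinking the input by a factor of $K$. Let $L=K^\theta$. Suppose that $K$ times more memory is worth $A$ units, and that a unit of credit is worth $\nu$ units. Shrinking a block by $K$ both speeds up the search and earns credit, so it is worth $1+\nu$.

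Passing to small blocks gains $(1+\nu)(2+\theta)+A$ and costs $N$. Passing to a shell gains $1+\nu$ and costs $\nu A\theta$, since only preprocessing pays for overlap. With $\theta=(1+\nu)/(A\nu)$, neither step loses as long as $N$ is at most the left side of
$$
A+2(1+\nu)+\frac{(1+\nu)^2}{A\nu}\ \ge\ 2(1+\nu)(1+\nu^{-1/2})\ \ge\ N^*. \tag{1}
$$
Here the first inequality is AM–GM, and the second is the definition of $N^*$ with $u=\sqrt\nu$.

## 3 Preliminaries

Throughout, $n$ is the number of vertices of the input graph, which we assume is large. We set $\varepsilon=\log^{-6}n$, and $C$ denotes a sufficiently large constant. The notation $\widetilde O$ hides powers of $\log n$. These powers may depend on our constants, but they are absolute in Lemmas 4, 5, and 10.

We use polynomially many events that hold with high probability, and we assume that they all hold. A run that exceeds its resource bounds is stopped.

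To *sample at threshold* $\tau$ is to pick each vertex independently with probability $\min\{1,C\log n/\tau\}$. With high probability, the sample meets each of polynomially many fixed sets that have more than $\tau$ elements.

**Instances.** An *instance* consists of a vertex set $X$, a coloring of $X$, and *source labels* $\sigma:X\to\mathbb Z_{\ge0}\cup\{\infty\}$. Its edges are the input edges inside the color classes, possibly all reversed. Their weights are nonnegative integers of the form $a\,w(u,v)+a'+\pi(u)-\pi(v)$, for stored integers $a,a'$ and a stored function $\pi$.

We again write $w$ for these weights and $d$ for distances. To *solve* the instance is to compute
$$
d_\sigma(v)=\min_{u\in X}\bigl(\sigma(u)+d(u,v)\bigr)\quad\text{for all }v\in X.
$$
Instances are closed under taking induced subgraphs, deleting the edges between the parts of a partition, reversal, and reweighting as above.

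Each level of our recursion multiplies the largest number by $n^{O(1)}$, and there are $o(\log n)$ levels. Thus numbers have $O(\log^2n)$ bits, and an instance takes $\widetilde O(|X|)$ space to describe. A *scale* is a positive integer power of two, or $1$, in this range. Bellman–Ford solves an instance in $|X|$ passes and $\widetilde O(|X|)$ space.

A *batch* is a collection of instances solved over the same passes. Its *volume* is their total number of vertices.

A *search of radius $R$ and error $\eta$* takes $\sigma$ and returns $\widehat d\ge d_\sigma$ such that $\widehat d(v)\le(1+\eta)d_\sigma(v)$ whenever $d_\sigma(v)\le R$.

**Paths.** A path *splits into $m$ pieces* by deleting $m-1$ of its edges. A piece may be a single vertex. We will repeatedly use the following observation.

> **(TV)** Suppose that a function on vertices takes values in an interval of length $I$, and increases by at most $w(e)$ along each edge $e$. Then its total variation along a path $P$ is at most $I+2w(P)$. The same holds with "decreases" in place of "increases".

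### 3.1 Random shifts

Given at most $n$ candidates and a radius $r>0$, draw independent standard exponential variables $E_p$. The *shift* of candidate $p$ is $\varphi_p=\vartheta\ln E_p$, where $\vartheta=r/(C\log n)$. The *winner* of a vector $a$ with finite minimum is the candidate that minimizes $a_p+\varphi_p$.

**Lemma 3.**

1. *With high probability, the winner $p$ of every vector $a$ has $a_p\le\min a+r$.*
2. *Let $a^0,\dots,a^m$ be fixed and coordinatewise nonincreasing, or coordinatewise nondecreasing. The winner changes $O(\log n)(1+|\min a^m-\min a^0|/r)$ times in expectation.*
3. *Let the $a_p$ be fixed functions on vertices. Suppose that they all increase by at most $w(e)$ along each edge $e$, or all decrease by at most $w(e)$. Along a fixed path $P$ from $u$ to $v$, the expected number of changes of the winner is*
$$
O(\log n)\Bigl(1+\frac{w(P)+|\min a(u)-\min a(v)|}{r}\Bigr).
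$$

*Proof.* With high probability, all $|\varphi_p|<r/2$, which gives Item 1.

For Item 2, set $\mu_p=e^{-a_p/\vartheta}$, so that the winner minimizes $E_p/\mu_p$. Consider two consecutive vectors of rates $\mu\le\mu'$, with sums $Z\le Z'$. Candidate $p$ wins both times if $E_p/\mu_p<E_q/\mu'_q$ for all $q\ne p$. This has probability at least $\mu_p/Z'$. Hence the winner changes with probability at most $1-Z/Z'\le\ln(Z'/Z)$. These bounds telescope, and $\ln Z$ is within $\ln n$ of $-\min a/\vartheta$.

For Item 3, subtract or add the length traveled along $P$ in every coordinate. This makes the sequence monotone and preserves the winners. ∎

An *out-clustering of radius $r$* takes all vertices as candidates, with $a_p(v)=d(p,v)$. The winner at $v$ is its *center*, and vertices with the same center form a *cluster*. An *in-clustering* uses $a_p(v)=d(v,p)$.

In both cases, each vertex is within distance $r$ of its center, and shortest paths between them stay in the cluster. A fixed path $P$ changes clusters $O(\log n)(1+w(P)/r)$ times in expectation. By Markov's inequality, this bound holds with high probability in one of $O(\log n)$ independent clusterings.

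A clustering is computed by solving one instance. Since distances are integers, only the integer parts of the shifts and the order of their fractional parts matter. We multiply the weights and these integer parts by $n$, and replace the fractional parts by their ranks. After adding a common multiple of $n$, the shifts become source labels. The residue of $d_\sigma(v)$ modulo $n$ then identifies the center of $v$.

### 3.2 Exact from approximate distances

We prove the following version of the reduction of [RHMGZ23] in Appendix A.

**Lemma 4.** *An instance with $x$ vertices can be solved with $\widetilde O(x)$ additional space and $\widetilde O(1)$ searches of unbounded radius and error $\log^{-3}n$. Each search is in an instance with the same vertices and positive weights.*

## 4 Streaming Shortest Paths

### 4.1 The block hierarchy

Let $G$ be the graph of an instance with $x$ vertices and positive weights. Fix a shortest path for every reachable pair, and let $\mathcal P$ consist of all subpaths of these paths. Then $|\mathcal P|\le n^4$.

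A *block* is a vertex set $B$, and $d_B$ denotes distance in $G[B]$. A *hub* of $B$ is a vertex $h$ for which we store $d_B(v,h)$ and $d_B(h,v)$ for all $v\in B$. It gives a *hub route* from $u$ to $v$ of length $d_B(u,h)+d_B(h,v)$. For hubs of the whole graph, we store overestimates of these distances.

Our first lemma produces an initial decomposition. It makes many cuts, so we will use it only with a small parameter $F$.

**Lemma 5 (Top-level blocks).** *Let $2\le F\le x/3$, and let $R$ be a scale. We can compute $\widetilde O(F)$ hubs of $G$ and $\widetilde O(1)$ families of disjoint blocks of size at most $x/F$ with the following property. With high probability, every $P\in\mathcal P$ with $w(P)\le R$ either*

- *has a hub route between its ends of length at most $(1+\eta)(w(P)+4\varepsilon R)$, or*
- *splits into $\widetilde O(F^3)$ pieces, each inside a block.*

*The construction uses $\widetilde O(F^2)$ searches of radius $2R$ and error $\eta\le1$ in $G$ and its reverse. It also uses $\widetilde O(Fx)$ space, $\widetilde O(1)$ passes, and $\widetilde O(1)$ batches. Each batch consists of disjoint induced subgraphs of one instance, each with at most $x/F$ vertices.*

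The second lemma is the step described in Section 2.2.

**Lemma 6 (Refining a block).** *Let $B$ be a block with $b$ vertices, let $K,L\ge1$, let $R$ be a scale, and put $\Delta=\varepsilon R$. By solving $\widetilde O(K^2L)$ instances on subsets of $B$ and using $\widetilde O(bK^2L)$ additional space, we can compute $O(\log n)$ refinements of $B$. With high probability, each refinement consists of:*

1. *$\widetilde O(K^2L)$ hubs of $B$;*
2. *disjoint small blocks of size at most $3\lceil b/(K^2L)\rceil$;*
3. *$\widetilde O(KL)$ disjoint sets $D\subseteq B$, called gates. Each gate has hubs $e_D,f_D$ with $d_B(e_D,v)\le\Delta$ and $d_B(v,f_D)\le\Delta$ for all $v\in D$. Its shell*
$$
S_D=\{z\in B:\ d_B(e_D,z)\le4R,\quad d_B(f_D,z)\ge d_B(e_D,z)+\Delta\}
$$
*has at most $b/K$ vertices.*

*Moreover, for every $P\in\mathcal P$ inside $B$ with $w(P)\le R$, some refinement satisfies one of the following:*

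- *there is a hub route between the ends of $P$ of length at most $w(P)+4\Delta$;*
- *the portion of $P$ before its first gate vertex (all of $P$ if there is none) splits into $\widetilde O(K)$ pieces, each inside a small block.*

We arrange the blocks in a *hierarchy* of constant depth. Fix constants $\gamma,\kappa>0$. The roots are the blocks of Lemma 5 with $F=n^\gamma$, for the various scales. Every block that is not a leaf is refined at every scale, with $K=n^\kappa$ and $L=n^{\theta\kappa}$. Its children are the resulting small blocks and shells.

The *type* of a block is the sequence of choices "small" or "shell" that leads to it from its root. The value $\theta\ge0$, and whether the block is a leaf, depend only on its type. Each type has a *shrinkage* $\alpha$, an *overlap* $\omega$, and a *cut exponent* $\chi$:

| | $\alpha$ | $\omega$ | $\chi$ |
|---|---|---|---|
| value at a root | $\gamma$ | $0$ | $0$ |
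| increase at a small block | $(2+\theta)\kappa$ | $0$ | $\kappa$ |
| increase at a shell | $\kappa$ | $\theta\kappa$ | $0$ |

We will always have $xn^{-\alpha}\ge1$. By Lemma 6, blocks of a given type then have $O(xn^{-\alpha})$ vertices each and total size $\widetilde O(xn^\omega)$. The overlap $\omega$ does not appear in the batches of the next lemma.

**Lemma 7 (Searching the hierarchy).** *Suppose that the hierarchy has been built for all top-level scales up to $R$, using searches of error at most $\eta\le1$. Then, with high probability, we can perform a search of radius $4R$ and error $\eta+O(\varepsilon)$ using:*

- *space within a polylogarithmic factor of that used to store the hierarchy;*
- *$\widetilde O(n^{3\gamma+\chi_{\max}})$ passes, where $\chi_{\max}$ is the largest cut exponent;*
- *for each leaf type, $\widetilde O(n^{3\gamma+\chi})$ batches of volume $\widetilde O(xn^{-\chi})$, whose instances have $O(xn^{-\alpha})$ vertices each.*

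We build hierarchies for $G$ and its reverse together, in increasing order of the top-level scale. Scale $1$ needs searches of radius $2$, which take two Bellman–Ford passes. Scale $2R$ needs searches of radius $4R$, which Lemma 7 supplies. Over $O(\log^2n)$ scales, the error grows to $O(\log^{-4}n)$. Lemma 4 then gives exact distances.

### 4.2 An algorithm with slightly superlinear space

**Proposition 8.** *Fix constants $c>c^*$ and $\delta,y_0>0$. With high probability, an instance with $x$ vertices can be solved in $\widetilde O(x^cn^\delta)$ passes and $\widetilde O(xn^{y_0})$ space.*

*Proof.* Let $N=1/c<N^*<8$, and choose $\zeta\in(0,1)$ with $(1-\zeta)N^*\ge N+2\zeta$. Define
$$
\psi(z)=\max\{0,2-2z\}^2,\qquad \Psi(y)=\psi(y/y_0).
$$
The function $\psi$ is convex and nonincreasing, with $\psi(1/2)=1$ and $\psi(1)=0$. Its derivative is $8$-Lipschitz.

Choose $\gamma$ so small that $\mu=1000\gamma/\zeta$ satisfies
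$$
\mu\le\min\{\delta,y_0\}/10,\qquad 16N\mu/y_0^2\le\zeta.
$$
Finally, let $\kappa\le c\gamma/20$ be a sufficiently small constant. We prove the following for all $y\ge0$; the case $y=y_0$ is the proposition.

> An instance with $x$ vertices can be solved in $\widetilde O(x^cn^{\delta+\Psi(y)})$ passes and $\widetilde O(xn^y)$ space.

We use induction on $x$. Recursive calls will have $O(xn^{-\gamma})$ vertices. Thus the recursion has constant depth, and the hidden factors remain polylogarithmic.

If $x\le n^\delta$ or $y\le y_0/2$, Bellman–Ford meets the bound. The case $y>y_0$ follows from $y=y_0$. So assume $x>n^\delta$ and $y_0/2<y\le y_0$.

Let $A=-N\Psi'(y-\mu)$, so that $0\le A\le8N/y_0$. On $[y-\mu,y+\mu]$, the function $-N\Psi'$ lies in $[A-\zeta,A]$. Hence, for $0\le\omega,\chi\le\mu$,
$$
\Psi(y-\omega)\le\Psi(y)+cA\omega,\qquad \Psi(y+\chi)\le\Psi(y)-c(A-\zeta)\chi. \tag{2}
$$

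**Choosing the hierarchy.** Define the *credit* and the *slack* of a type by
$$
p=\alpha-A\omega,\qquad q=\alpha-(N-A+\zeta)\chi-5N\gamma.
$$
A type is a leaf exactly when $q\ge0$. For any other type, let $\Omega(p)=5N\gamma(1-\psi(p/\gamma))$ and $\nu=\Omega'(p)\ge0$, and choose
$$
\theta=\min\Bigl\{N,\ \frac{(1-\zeta)(1+\nu)}{A\nu}\Bigr\},
$$
with $\theta=N$ if $A\nu=0$.

Consider the potential $\Phi=q+\Omega(p)$, which equals $\gamma$ at a root. Passing to a shell increases $q$ by $\kappa$ and $p$ by $(1-A\theta)\kappa$. Up to $O(\kappa^2)$, it therefore increases $\Phi$ by
$$
(1+\nu-A\nu\theta)\kappa\ \ge\ \zeta\kappa.
$$
Passing to a small block increases $\Phi$, up to $O(\kappa^2)$, by
$$
\bigl((1+\nu)(2+\theta)+A-N-\zeta\bigr)\kappa\ \ge\ \zeta\kappa.
$$
This inequality is immediate if $\theta=N$. Otherwise, (1) gives $(1+\nu)(2+\theta)+A\ge(1-\zeta)N^*\ge N+2\zeta$. The constants in $O(\kappa^2)$ do not depend on $\kappa$ or $y$. For small $\kappa$, every step thus increases $\Phi$ by at least $\zeta\kappa/2$.

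A non-leaf type has $q<0<\Phi$, which has two consequences. First, $\Omega(p)>0$, so
$$
p>\gamma/2. \tag{3}
$$
Second, $\Phi<5N\gamma<40\gamma$. The hierarchy therefore has depth at most $80\gamma/(\zeta\kappa)+1$. Each step adds at most $10\kappa$ to each exponent, so $\alpha,\omega,\chi\le\mu$ for all types. In particular, $xn^{-\alpha}\ge1$ and (2) applies.

**Space and passes.** We have $K^2L\le n^{10\kappa}$. The hierarchy takes $\widetilde O(xn^{\mu+10\kappa})\le\widetilde O(xn^y)$ space. Let $T=x^cn^{\delta+\Psi(y)}$. There are four costs.

1. *Top-level batches.* There are $\widetilde O(1)$ of them, with volume at most $x$. We solve them with space exponent $y$ in $\widetilde O(T)$ passes.

2. *Refinements.* We refine all blocks of one type simultaneously, with space exponent $y-\omega$. This takes $\widetilde O(xn^y)$ space. By (2), the number of passes is
$$
\widetilde O\bigl(n^{10\kappa}(xn^{-\alpha})^cn^{\delta+\Psi(y-\omega)}\bigr)\le\widetilde O(Tn^{10\kappa-cp}).
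$$
This is $\widetilde O(T)$ by (3) and $\kappa\le c\gamma/20$.

3. *Batches of the searches.* Lemmas 4 and 5 require $\widetilde O(n^{2\gamma})$ searches in total. We solve the batches of a leaf type with space exponent $y+\chi$, again in $\widetilde O(xn^y)$ space. By (2), the number of passes is
$$
\widetilde O\bigl(n^{5\gamma+\chi}(xn^{-\alpha})^cn^{\delta+\Psi(y+\chi)}\bigr)\le\widetilde O(Tn^{-cq}).
$$
This is $\widetilde O(T)$ because $q\ge0$ at a leaf.

4. *Other passes.* There are $\widetilde O(n^{5\gamma+\mu})\le\widetilde O(n^\delta)$ of them.

There are constantly many types, so the total is $\widetilde O(T)$. ∎

### 4.3 Proof of Theorem 1

It remains to reduce the space. We first show that, for an absolute constant $C_0$, an instance with $x\ge\sqrt n$ vertices reduces to $\log^{C_0}n$ instances with at most $2x/\log n$ vertices each. These are solved one after another, with $\log^{C_0}n$ additional passes and $x\log^{C_0}n$ additional space.

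Apply Lemma 4, and then apply Lemma 5 with $F=\log n$ in increasing order of scale. Given the scales up to $R$, we perform a search of radius $4R$ by repeating two operations $\widetilde O(F^3)$ times:

- solve every block, using the current estimates as source labels;
- relax every edge and every hub route.

A shortest path of length at most $4R$ splits into $O(1)$ pieces of length at most $R$. Apply Lemma 5 to each piece $Q$ that has an edge, at a scale between $w(Q)$ and $2w(Q)$. This shows that the error grows by $O(\varepsilon)$ per scale, as before.

Every batch here consists of disjoint induced subgraphs of one instance, each of size at most $x/F$. We pack them into $O(F)$ groups of size at most $2x/F$. Each group is a single instance, with colors separating its members. This proves the reduction.

Now fix a small constant $y_0<1/2$, and iterate the reduction until the instances have at most $n^{1-y_0}$ vertices. The depth is $(1+o(1))y_0\log n/\log\log n$. Thus there are at most $n^{2C_0y_0}$ calls, and the suspended calls occupy $\widetilde O(n)$ space in total.

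Proposition 8 solves each remaining instance in $\widetilde O(n)$ space and $\widetilde O(n^{c+\delta'})$ passes, for any constants $c>c^*$ and $\delta'>0$. Choose the constants so that $c+\delta'+2C_0y_0<c^*+\delta$.

Finally, run this algorithm with weights $nw+1$, with $\sigma(s)=0$ and all other labels infinite. Dividing the distances by $n$ and rounding down gives the original distances. One more pass finds a tight incoming edge for each reachable vertex other than $s$. The modified weights are positive, so these edges form a shortest-path tree. ∎

## 5 Constructing the Blocks

We first show how sampling makes distance balls small, and how to turn small balls into blocks. We then prove Lemmas 5 and 6.

### 5.1 Small balls

**Lemma 9.** *Let $U$ be a vertex set, let $\xi\le\Delta$, and sample $H\subseteq U$ at threshold $\tau$. Call $z\in U$ free if no $h\in H$ has both $d(z,h)\le\Delta$ and $d(h,z)\le\Delta$. With high probability, the following holds for every choice of sets $X_h$ with*
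$$
\{v:d(v,h)\le\xi\}\subseteq X_h\subseteq\{v:d(v,h)\le\Delta\}.
$$
*For each $v\in U$, at most $3\tau$ free vertices $z$ have $d(v,z)\le\xi$ and belong to the same sets $X_h$ as $v$.*

*Proof.* For $v,z\in U$, consider the sets
$$
\{z'\in U:d(z,z')\le\Delta,\ d(z',z)\le\Delta\}
\quad\text{and}\quad
\{z'\in U:d(v,z')\le\xi,\ d(z,z')>\Delta\}.
$$
With high probability, each such set that avoids $H$ has at most $\tau$ elements.

Let $Z$ be the set of vertices counted in the lemma, and let $z\in Z$. The first set avoids $H$ because $z$ is free. The second avoids $H$ because an element $h\in H$ of it would give $v\in X_h$ and $z\notin X_h$.

Every pair $(z,z')\in Z^2$ has $d(z,z')>\Delta$, or $d(z',z)>\Delta$, or both distances at most $\Delta$. Each case accounts for at most $\tau|Z|$ pairs. Hence $|Z|\le3\tau$. ∎

**Lemma 10.** *Suppose that an instance has $x$ vertices and positive weights, and that each vertex reaches at most $b$ vertices within distance $r$. We can compute $O(\log n)$ independent out-clusterings of radius $r$ using $\widetilde O(x)$ space, $\widetilde O(1)$ passes, and $\widetilde O(1)$ batches. Each batch consists of disjoint induced subgraphs of one instance, each with at most $b$ vertices.*

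*Proof.* Start with a radius $r/2^i<1$, for which all clusters are singletons, and double the radius until it equals $r$.

Suppose that we have $O(\log n)$ clusterings of radius $r'\le r/2$. Their clusters have at most $b$ vertices. Fix a shortest path for every pair at distance at most $2r'$. With high probability, each of these paths splits into $O(\log n)$ pieces inside the clusters of one clustering.

In the instance that defines a clustering of radius $2r'$, optimal paths have length at most $2r'$ before rescaling. We therefore solve it in $O(\log n)$ rounds. Each round solves all the old clusters from the current labels and then relaxes all edges. ∎

### 5.2 Top-level blocks

*Proof of Lemma 5.* Sample hubs $H$ at threshold $\tau=x/(3F)$, so that $|H|=\widetilde O(F)$. Estimate distances to and from each hub by searches. Set
$$
\Delta=\varepsilon R,\qquad M=10(|H|+1),\qquad \xi=\Delta/(2M).
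$$

Remove every vertex whose estimated distances to and from some hub are both at most $2\Delta$. The remaining vertices are free in the sense of Lemma 9. A path through a removed vertex has the required hub route.

For each hub $h$, construct nested sets $X_{h,0}=\{h\},X_{h,1},\dots,X_{h,M}$. The set $X_{h,i+1}$ consists of the vertices whose estimated distance to $X_{h,i}$ is at most $2\xi$. This takes $\widetilde O(F^2)$ searches in total. Let $g_h(v)$ be the first index $i$ with $v\in X_{h,i}$, or $M+1$ if there is none. Then
$$
d(v,v')\le\xi\quad\Longrightarrow\quad g_h(v)\le g_h(v')+1. \tag{4}
$$

Repeat the following $O(\log n)$ times. Choose independent uniform indices $i_h\in\{1,\dots,M\}$, and let $X_h=X_{h,i_h}$. Partition the remaining vertices into *cells* by their membership in these sets, and delete the edges between cells. By Lemma 9, each vertex now reaches at most $x/F$ vertices within distance $\xi$. Apply Lemma 10 with radius $\xi$, and output its clusters as blocks.

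Consider $P\in\mathcal P$ with $w(P)\le R$ and no removed vertex. Split it into $O(R/\xi)=\widetilde O(F)$ pieces of length at most $\xi$. On each piece, (4) shows that $g_h$ is within $1$ of its running maximum. Cut the piece whenever one of these maxima increases, which happens at most $|H|(M+1)$ times.

This gives $\widetilde O(F^3)$ pieces, on each of which every $g_h$ takes at most two consecutive values. In one repetition, such a piece lies in a single cell with probability at least $1-|H|/M\ge0.9$. With high probability, this happens in some repetition. One of that repetition's clusterings then cuts the piece only $O(\log n)$ times. ∎

### 5.3 Refining a block

*Proof of Lemma 6.* We write $d$ for $d_B$ and set $\tau=\lceil b/(K^2L)\rceil$. We describe one refinement and follow a fixed path $P$ through it. Distances for each hub are obtained by solving two instances on $B$.

**Step 1: cells.** Sample hubs $H_1$ at threshold $b/K$. For each $h\in H_1$, choose $U_h$ uniformly from $[0,\Delta)$, and give $v$ the coordinate
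$$
\Bigl\lfloor\frac{\min\{d(v,h),5R\}+U_h}{\Delta}\Bigr\rfloor.
$$
Vertices with equal coordinates form a cell. By (TV), each coordinate changes at most $7R/\Delta$ times along $P$ in expectation. Thus $P$ changes cells $\widetilde O(K)$ times in expectation.

For $e,f\in B$, let
$$
S(e,f)=\{z:d(e,z)\le4R,\ d(f,z)\ge d(e,z)+\Delta\}.
$$
A hub of $H_1$ in $S(e,f)$ gives $e$ and $f$ different coordinates. Hence, with high probability, $|S(e,f)|\le b/K$ whenever $e$ and $f$ share a cell.

**Step 2: diamonds.** Delete the edges between cells, and compute an out-clustering and an in-clustering of radius $\Delta$. A *diamond* $D$ is a nonempty intersection of two clusters, one from each. Let $e_D$ and $f_D$ be their respective centers. These lie in the same cell, so $|S(e_D,f_D)|\le b/K$.

Apply Lemma 3 to each piece of $P$ inside a cell. It shows that $P$ changes diamonds $\widetilde O(K)$ times in expectation.

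**Step 3: gates.** Make each diamond $D$ a gate independently with probability $\min\{1,|D|/(K\tau)\}$. For each gate, make $e_D$ and $f_D$ hubs. The expected number of gates is at most $b/(K\tau)\le KL$, so there are $\widetilde O(KL)$ with high probability. This proves Item 3.

A fixed collection of diamonds of total size $m$ contains no gate with probability at most $e^{-m/(K\tau)}$. Let $P'$ be the portion of $P$ before its first gate vertex. With high probability, the distinct diamonds visited by $P'$ have total size $O(K\tau\log n)$.

**Step 4: small blocks.** Independently sample hubs $H_2$ at threshold $\tau$. There are $\widetilde O(K^2L)$ of them. For each $h\in H_2$, let $X_h=\{v:d(v,h)\le\Delta+U'_h\}$, with $U'_h$ uniform in $[0,\Delta)$.

In each diamond $D$, remove the vertices that are within distance $2\Delta$, in both directions, of a hub in $H_2\cap D$. Partition the rest into *subcells* by membership in the sets $X_h$ with $h\in H_2\cap D$. Delete the edges between subcells, and compute an out-clustering of radius $\Delta$. Its clusters are the small blocks. By Lemma 9, applied to each diamond with radii $\Delta$ and $2\Delta$, they have at most $3\tau$ vertices.

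If $P'$ contains a removed vertex, then $P$ has a hub route of length at most $w(P)+4\Delta$. Otherwise, we count the cuts of $P'$. The diamonds that it visits contain $\widetilde O(K)$ hubs of $H_2$ in expectation. By (TV), membership in each of their sets $X_h$ changes $O(R/\Delta)$ times along $P$ in expectation. This counts all visits to a diamond together. Thus $P'$ changes subcells $\widetilde O(K)$ times in expectation, and by Lemma 3 the same holds for small blocks.

By Markov's inequality, one refinement satisfies the conclusion for $P$ with constant probability. With $O(\log n)$ independent refinements, it holds for all paths in $\mathcal P$ with high probability. ∎

## 6 Searching the Hierarchy

This section proves Lemma 7. Fix a scale $R^*\le4R$. We will compute estimates $\ell\ge d_\sigma$ such that
$$
\ell(v)\le(1+\eta+O(\varepsilon))\,d_\sigma(v)+O(\varepsilon R^*)
\quad\text{whenever }d_\sigma(v)\le R^*. \tag{5}
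$$
Taking the minimum over all $R^*$ gives the required search. Vertices with $d_\sigma(v)=0$ already have the correct source label, since weights are positive.

### 6.1 The search

Give each leaf type a *width* $\rho$, the largest power of two (possibly fractional) that is at most
$$
\frac{\varepsilon R^*}{n^{3\gamma+\chi}\log^Cn}.
$$
Let $\rho_0$ be the smallest width. The search runs in *ticks* $t=0,\rho_0,2\rho_0,\dots,4R^*$. When forming an instance, we rescale lengths if necessary to make the ticks integral.

During the search, each refinement issues subsets of its shells, called *parts*. We give the rule in Section 6.2. The parts determine *active sets* as follows.

- Each root is an active set of itself from the start.
- If $X$ is an active set of $B$, then $X\cap B'$ is an active set of each small block $B'$ of $B$.
- If $X$ is an active set of $B$ and a refinement of $B$ has issued a part $Z\subseteq S_D$, then $X\cap Z$ is an active set of the shell $S_D$.

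An active set is formed as soon as the sets defining it exist, and it never changes. We discard empty sets.

Initially $\ell=\sigma$. Tick $t$ has four steps.

1. Each gate $D$ that is not yet triggered and contains a vertex with $\ell(v)\le t$ becomes *triggered*. Record $t_D=t$.
2. Issue parts and form active sets.
3. *Advance* each active set of each leaf whose width divides $t$.
4. Relax all edges of $G$ and all hub routes in the hierarchy, including the top-level ones.

We now define an advance. An active set $X$ of a leaf of width $\rho$ keeps a set $Y$ of unsettled vertices, initially $X$. It also keeps a value $\lambda(u)$ for each settled vertex $u$. Give each $v\in Y$ the source label
$$
\max\Bigl\{t,\ \min\bigl\{\ell(v),\ \min_{u\in X\setminus Y}(\lambda(u)+w(u,v))\bigr\}\Bigr\}.
$$
Settle the vertices whose distance in $G[Y]$ from these labels is less than $t+\rho$. For each of them, let $\lambda(v)$ be this distance and set $\ell(v)\gets\min\{\ell(v),\lambda(v)\}$.

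All operations preserve $\ell\ge d_\sigma$. A vertex settled at tick $t$ has $t\le\lambda(v)<t+\rho$. If advances are continued indefinitely, then
$$
\lambda(v)\le\lambda(u)+w(u,v)\quad\text{for every edge }(u,v)\text{ of }G[X]\text{ with }u\text{ settled}. \tag{6}
$$
To see this, consider the advance whose window $[t,t+\rho)$ contains $\lambda(u)+w(u,v)$. Either $v$ was settled earlier with $\lambda(v)<t$, or this advance settles it with at most the stated value.

Say that $v$ is *reached by time $T$* if $\ell(v)\le T$ at the start of the first tick at or after $T$. A part or active set is *available at time $T$* if it is formed no later than that tick. Suppose that $u$ is reached by time $T$. Then:

- **(R1)** An edge or hub route from $u$ to $v$ of length $m$ makes $v$ reached by time $T+m+\rho_0$.
- **(R2)** Let $Q$ be a path from $u$ to $v$ inside an active set of a leaf of width $\rho$, and let this set be available at time $T$. Then $v$ is reached by time $T+w(Q)+\rho$.

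The first statement follows from Step 4. For the second, let $t<T+\rho$ be the first multiple of $\rho$ at or after $T$. Then $\lambda(u)\le t$, and (6) gives $\lambda(v)\le t+w(Q)$.

### 6.2 Assigning vertices to shells

Fix a refinement of a block $B$ at some scale. In this subsection, $R$ denotes that scale, $\Delta=\varepsilon R$, and $d=d_B$.

Trigger times can depend on earlier random choices. We therefore draw new shifts whenever we issue parts, and use dyadic intervals to limit how often a vertex takes part.

For a gate $D$ triggered by tick $t$, define
$$
a_D^t(z)=d(e_D,z)-\min\{t-t_D,2R\},\qquad g_t(z)=\min\bigl\{2R,\ \min_Da_D^t(z)\bigr\}.
$$
Before the first tick, let $g\equiv2R$. The function $g_t$ takes values in $[-2R,2R]$ and is nonincreasing in $t$. It increases by at most $w(e)$ along each edge $e$ of $G[B]$.

Number the ticks from zero and group them into dyadic intervals. Let $J=O(\log n)$ be the number of dyadic lengths, and put $\Delta'=\Delta/J$.

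At the last tick $t$ of a dyadic interval $I$, let $Z_I$ be the set of vertices where $g$ has decreased by at least $\Delta'$ since the tick before $I$. Draw $O(\log n)$ fresh sets of shifts of radius $\Delta$, with the triggered gates as candidates. For each draw and each triggered gate $D$, issue the part
$$
\{z\in Z_I\cap S_D:\ D\text{ is the winner of }a^t(z)\}.
$$

**Lemma 11.** *Each vertex lies in $\widetilde O(1)$ parts of the refinement. Moreover, with high probability, the following holds for every $Q\in\mathcal P$ inside $B$ with $w(Q)\le R$. If the first vertex of $Q$ lies in a gate and is reached by time $T$, then either*

1. *its last vertex is reached by time $T+w(Q)+7\Delta+2\rho_0$, or*
2. *$Q$ splits into $\widetilde O(1)$ pieces, each inside a part available at time $T$.*

*Proof.* At each vertex, $g$ decreases by at most $4R$ in total. Thus the vertex lies in $Z_I$ for at most $4R/\Delta'$ intervals of each length. It lies in at most one part per draw, which proves the first claim.

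The functions $a_D^t$ are determined before the shifts of $I$ are drawn. We can therefore apply Lemma 3(3), with a union bound over $\mathcal P$. With high probability, for every $I$, every path in $\mathcal P$ inside $B$ of length at most $R$ on which $g_t<2R$ has $\widetilde O(1)$ changes of winner in some draw.

Now let $t$ be the first tick at or after $T$. For $z\in Q$, let $m(z)$ be the length of $Q$ up to $z$. The gate containing the first vertex is triggered by tick $t$, so
$$
g_t(z)\le m(z)+\Delta. \tag{7}
$$

Partition the ticks up to $t$ into at most $J$ consecutive dyadic intervals $I_1,\dots,I_j$. Let $t_i$ be the last tick of $I_i$, and write $g_{t_0}\equiv2R$. By (TV), each $g_{t_i}$ has total variation at most $6R$ along $Q$. Hence $Q$ splits into $O(JR/\Delta')=\widetilde O(1)$ pieces on which every $g_{t_i}$ stays within $\Delta'/2$ of its value at the piece's first vertex.

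Fix a piece, with first vertex $z_0$. By (7), the total decrease of $g$ at $z_0$ is at least $R-\Delta>2J\Delta'$. Let $i$ be the last index with
$$
g_{t_{i-1}}(z_0)-g_{t_i}(z_0)\ge2\Delta'.
$$
The whole piece then lies in $Z_{I_i}$. By the choice of $i$ and (7), each of its vertices satisfies
$$
g_{t_i}(z)\le g_t(z)+2J\Delta'+\Delta'\le m(z)+4\Delta<2R.
$$

Choose a draw for $I_i$ with $\widetilde O(1)$ changes of winner on this piece. If $D$ wins at $z$, Lemma 3(1) gives $a_D^{t_i}(z)\le m(z)+5\Delta$. Consequently,
$$
d(e_D,z)\le4R,\qquad t_D+d(e_D,z)\le t+m(z)+5\Delta. \tag{8}
$$

If every vertex of every piece lies in its winner's shell, we obtain the second outcome. Otherwise, take $z\notin S_D$ with winner $D$. The first bound in (8) gives $d(f_D,z)<d(e_D,z)+\Delta$. Some vertex of $D$ has label at most $t_D$, and it is within distance $\Delta$ of $f_D$. At tick $t$, the hub route through $f_D$ therefore gives the last vertex of $Q$ a label at most
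$$
t_D+\Delta+d(e_D,z)+\Delta+w(Q)-m(z)\le t+w(Q)+7\Delta.
$$
Since $t<T+\rho_0$, this is the first outcome. ∎

Each block has $\widetilde O(1)$ refinements, and the hierarchy has constant depth. Lemma 11 therefore implies that **each vertex lies in $\widetilde O(1)$ active sets during the entire search.**

### 6.3 Following a path through the hierarchy

**Lemma 12.** *Let $B$ have cut exponent $\chi$. Let $Q\in\mathcal P$ lie in an active set of $B$ that is available at time $T$, and let its first vertex be reached by time $T$. Then its last vertex is reached by time*
$$
T+(1+O(\varepsilon))w(Q)+\sum_{\mathsf t}\widetilde O(n^{\chi_{\mathsf t}-\chi})\rho_{\mathsf t}.
$$
*The sum is over the leaf types $\mathsf t$ that extend the type of $B$, with cut exponents $\chi_{\mathsf t}$ and widths $\rho_{\mathsf t}$.*

*Proof.* We use induction from the leaves, where the claim is (R2). A path with no edges is trivial. Otherwise, choose a scale between $w(Q)$ and $2w(Q)$, so that $\Delta=O(\varepsilon w(Q))$. Take the refinement given by Lemma 6 at this scale. If it supplies a hub route, apply (R1).

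Otherwise, the prefix before the first gate vertex splits into $\widetilde O(n^\kappa)$ pieces in active sets of small blocks. These have cut exponent $\chi+\kappa$. Apply the induction hypothesis to the pieces in order, and (R1) to the edges between them.

If a suffix remains, apply Lemma 11 at the time by which we have reached its first vertex. Either we finish with an additional delay of $7\Delta+2\rho_0$, or the suffix splits into $\widetilde O(1)$ pieces in available active sets of shells. These have cut exponent $\chi$, and we apply the induction hypothesis again.

The pieces are disjoint, so each level adds $O(\varepsilon)$ to the relative error. The $\widetilde O(n^\kappa)$ connecting edges each cost a delay of $\rho_0$. These delays are absorbed by the term for any leaf type below a small block. ∎

To prove (5), take a vertex $v$ with $d_\sigma(v)\le R^*$ and a path in $\mathcal P$ that attains this value. Its first vertex $u$ is reached by time $\sigma(u)$. Split the path into $O(1)$ pieces of length at most the largest top-level scale built so far.

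Apply Lemma 5 to each piece that has an edge, at a scale within a factor of two of its length. The piece either has a hub route of relative error $\eta+O(\varepsilon)$, or splits into $\widetilde O(n^{3\gamma})$ pieces inside roots. By Lemma 12 and (R1), the total additive delay is
$$
\sum_{\mathsf t}\widetilde O(n^{3\gamma+\chi_{\mathsf t}})\rho_{\mathsf t}=O(\varepsilon R^*),
$$
provided that the constant $C$ in the widths is large enough. All times in this argument are at most $3R^*$, so they occur before the last tick. This proves (5).

### 6.4 Space and passes

Steps 1 and 2 and the hub relaxations take place in memory. The edge relaxations take one pass per tick. It remains to implement the advances without solving all of $G[Y]$ each time.

**Lemma 13.** *With high probability, the advances of an active set $X$ can be performed in $\widetilde O(|X|)$ additional space. Each advance uses $\widetilde O(1)$ passes and solves $\widetilde O(1)$ instances on subsets of $X$. The expected total size of these instances over the entire search is $\widetilde O(|X|)$.*

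*Proof.* Fix all random choices of the search defined in Sections 6.1 and 6.2. This fixes the sets $Y$ and their source labels. The randomness below is used only to compute the prescribed outcomes, so it is independent of them.

Draw $O(\log n)$ sets of shifts of radius $\rho$ on $X$, once. For each set, maintain the in-clustering of $G[Y]$, together with each vertex's winning value. Initially this requires solving one instance on $X$. A cluster is *hit* in an advance if it contains a vertex that the advance settles.

*Finding the settled vertices.* Compute the source labels in one pass. Then repeat the following $O(\log n)$ times:

- mark every cluster, in every clustering, that contains a vertex with current value below $t+\rho$;
- solve the subgraph induced by the union of the marked clusters, using the current values as source labels;
- relax all edges of $G[Y]$.

Only hit clusters are marked. Every vertex to be settled has an optimal path of length less than $\rho$, since all source labels are at least $t$. With high probability, this path changes clusters $O(\log n)$ times in one of the clusterings. Each repetition completes at least one more of its pieces. We thus find all the settled vertices and their exact values.

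*Updating a clustering.* A vertex in a cluster that was not hit keeps its center and value. Indeed, its path to the center survives, and deletions do not decrease any distance.

For the unsettled vertices of the hit clusters, solve the reversed instance induced by them. The source label of a vertex is the minimum of its own shift and the values offered by its out-neighbors in clusters that were not hit. These labels take one pass to compute.

*Total size.* Fix one set of shifts and a vertex $v$. While $v\in Y$, the vector of distances from $v$ in $G[Y]$ is nondecreasing and has minimum zero. Here we give deleted candidates distance $\infty$. By Lemma 3(2), the center of $v$ changes $O(\log n)$ times in expectation.

If a cluster is hit at tick $t$, its center is within distance $\rho$ of a vertex settled then. By (6), the center is settled at tick $t$ or $t+\rho$. Each center's cluster is therefore hit in at most two advances. Thus $v$ lies in a hit cluster in $O(\log n)$ advances in expectation. Summing over vertices and sets of shifts proves the bound. ∎

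*Proof of Lemma 7.* Correctness follows from (5). There are $\widetilde O(n^{3\gamma+\chi_{\max}})$ ticks, and the active sets share their passes. The active sets have total size $\widetilde O(x)$. Together with the parts, they fit within the stated space.

By Lemma 13, all instances have expected total size $\widetilde O(x)$. If an attempt exceeds four times this bound, we stop it and restart with fresh randomness. With high probability, $O(\log n)$ attempts suffice.

A leaf type advances at $\widetilde O(n^{3\gamma+\chi})$ ticks, with $\widetilde O(1)$ batches at each. Its instances have $O(xn^{-\alpha})\le O(xn^{-\chi})$ vertices, since $\alpha\ge\chi$. Split each batch greedily into batches of volume $O(xn^{-\chi})$. As the total volume is $\widetilde O(x)$, this adds only $\widetilde O(n^\chi)$ batches. ∎

## 7 Conclusion

Exact directed shortest paths can be computed in $\widetilde O(n)$ space and $O(n^{0.139})$ passes. This does not determine the pass complexity of the problem. We prove no lower bound, and we do not settle whether $n^{o(1)}$ passes suffice, as asked in [HLMT26].

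The constant $c^*$ comes from the tradeoff in Lemma 6, which we do not know to be tight.

**Problem 14.** *Can the shells in Lemma 6 be replaced by polynomially smaller blocks of the same total size, while still permitting an assignment as in Lemma 11?*

Such a construction would lower the exponent through the recursion of Section 4.

## Appendix A: Exact SSSP from Approximate SSSP

We prove Lemma 4 by the smoothing method of [RHMGZ23], in a form that stays within our class of instances.

Choose an integer $Z\ge2$ that exceeds every finite value of $d_\sigma$, and cap all source labels at $Z$. The new distances are $\min\{d_\sigma,Z\}$, so they determine the old ones. Double all weights, all labels, and $Z$, so that all distances are even.

**One phase.** Let $\delta_0$ be the smallest power of two that is at least $MZ$. Here $M=O(\log^2n)$ is an integer large enough that $M\ge1+\log_2\delta_0$. Put $\delta_i=\delta_0/2^i$.

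Starting with $y_0=M\sigma$, we construct integer vectors satisfying
$$
Md_\sigma\le y_i\le M\sigma,\qquad y_i(v)\le y_i(u)+(M+i)d(u,v)+\delta_i\quad\text{for all }u,v. \tag{9}
$$
This holds for $i=0$. Given $y_i$ with $\delta_i\ge1$, let
$$
y^*(v)=\min_u\bigl(y_i(u)+(M+i+1)d(u,v)\bigr).
$$
By (9), we have $y^*\ge Md_\sigma$ and $y_i-\delta_i\le y^*\le y_i$. Moreover, a minimizing $u$ satisfies $d(u,v)\le\delta_i$. Along an optimal path, $y^*$ thus varies by at most $2M\delta_i$, and $y_i$ varies by at most $3M\delta_i$.

Color the vertices according to the interval of length $8M\delta_i$ that contains their value $y_i$. Do this twice, shifting the intervals by $4M\delta_i$ the second time. Every optimal path is monochromatic in one of the two colorings.

For each coloring, form an instance with weights $(M+i+1)w$. The source label of a vertex is $y_i$ minus the left endpoint of its interval. All distances in this instance are less than $8M\delta_i$.

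To make its weights positive, multiply weights and labels by $n^2$ and add $1$ to each weight. Run a search of error $\log^{-3}n$, divide the result by $n^2$, and round down. This overestimates each distance by at most
$$
8M\delta_i\log^{-3}n+2/n\le\delta_i/2.
$$

Add back the left endpoints, and let $y_{i+1}$ be the minimum of $y_i$ and the two results. Then $y^*\le y_{i+1}\le y^*+\delta_i/2$. Since $y^*(v)\le y^*(u)+(M+i+1)d(u,v)$, this proves (9) for $i+1$.

After at most $M$ steps, $\delta_i<1$. By integrality, the resulting vector $y$ satisfies $y(v)\le y(u)+2Mw(u,v)$ on every edge. Set $\pi=\lfloor y/(2M)\rfloor$. Then the weights $w(u,v)+\pi(u)-\pi(v)$ and labels $\sigma-\pi$ are nonnegative. With these weights and labels, the distances become
$$
d_\sigma-\pi\le\lceil d_\sigma/2\rceil.
$$

**Finishing.** After $O(\log Z)$ phases, every remaining distance is $0$ or $1$. Each original doubled distance is the sum of the potentials $\pi$ plus this remainder. It is even, so it is determined. We have used $\widetilde O(1)$ searches and stored $\widetilde O(x)$ words. ∎
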